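\documentclass{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\defn}[1]{\textbf{\emph{#1}}}
\newcommand{\poly}{\operatorname{poly}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\bin}{\textsf{bin}}
\newcommand{\fp}{\textsf{fp}}
\newcommand{\pad}{\textsf{pad}}
\newcommand{\sd}{\mathbin{\triangle}}
\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}
\newtheorem{cor}{Corollary}
\newtheorem{fact}{Fact}
\newtheorem{rmk}{Remark}

\title{Stable Hashing: Optimal Load Factors Without Ideal Hash Functions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A hash table is stable if it does not move its records between resizes. Iceberg hashing is a stable, resizable, cache-efficient, constant-time hash table with load factor $1-O(\log\log n/\log n)$. For $\Theta(\log n)$-bit keys it fails with probability $2^{-n^{1-\eps}}$, provided that fully random hash functions are available.

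We remove the need for fully random hash functions, and we raise the load factor to $1-O(\log w/w)$ for every word size $w\le n^{o(1)}$. We then prove that this load factor is optimal: a stable table whose queries make $t$ probes with high probability has load factor $1-\Omega(\log w/(tw))$, however it encodes its metadata.

Finally, we show that this barrier can be passed if constant time is required only in expectation. For logarithmic word size we construct a stable table with load factor $1-O(1/\log^{2-\eps}n)$, which spends $o(1)$ bits per key beyond the keys themselves. The exponent $2$ is optimal.
\end{abstract}

\section{Introduction}

A program that keeps a pointer into a hash table relies on the table to leave the record where it is. A table that moves records only while it is being resized is called \defn{stable}. Stability is easy to provide when memory is plentiful. It becomes an algorithmic problem when the table must be almost full: deletions open holes in places that the table did not choose, new keys must go into these holes, and queries must find them there.

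Bender, Conway, Farach-Colton, Kuszmaul, and Tagliavini \cite{iceberg} showed that stability is compatible with the other standard goals of hashing. Their Iceberg hash table has all of the following properties.

\medskip
\noindent\textbf{Time:} operations take constant time and incur $1+o(1)$ cache misses in expectation.

\smallskip
\noindent\textbf{Space:} the table is resized dynamically and has load factor $1-O(\log\log n/\log n)$.

\smallskip
\noindent\textbf{Functionality:} the table is stable and, given fully random hash functions and $\Theta(\log n)$-bit keys, it fails with probability $2^{-n^{1-\eps}}$.
\medskip

Later work improved on these properties one at a time. Kuszmaul \cite{kus} obtained the failure probability without ideal hash functions, and Bender, Kuszmaul, and Zhou \cite{bkz} reached load factor $1$ by moving keys. Neither result retains the combination. Can the combination be achieved with explicit hash functions? And how full can a stable table be?

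\paragraph{This paper: the limits of stable hashing.}
We answer the first question positively. We answer the second up to a constant factor in the unused space for high-probability constant time, and up to a factor of $\log^{\eps}n$ for expected constant time. In the following summary of stable tables, $w$ is the word size and all hash functions are explicit.

\begin{center}
\begin{tabular}{|l|l|l|l|}
\hline
& Time & Load factor & Failure probability\\ \hline
Iceberg \cite{iceberg} & $O(1)$ & $1-O(\log\log n/\log n)$ & $1/\poly n$\\ \hline
Theorem \ref{thm:main} & $O(1)$ & $1-O(\log w/w)$ & $2^{-n^{1-\eps}}$ if $w=\Theta(\log n)$\\
& & (optimal) & $n^{-\omega(1)}$ if $w=\omega(\log n)$\\ \hline
Theorem \ref{thm:expected} & $O(1)$ expected & $1-O(1/\log^{2-\eps}n)$ & $1/\poly n$\\
& & (optimal exponent) & \\ \hline
\end{tabular}
\end{center}

Theorem \ref{thm:main} also has the resizing and cache guarantees of Iceberg hashing. Theorem \ref{thm:expected} is for a fixed capacity and $w=\Theta(\log n)$, and it makes no $1+o(1)$ cache guarantee. All of our results concern tables that store each key verbatim. We do not revisit the quotiented variant in \cite[Section 7]{iceberg}.

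\subsection{The guarantees and their limits}

\paragraph{Very-high probability with explicit hash functions.}
The standard constant-time hash families of high independence rest on random expanders, and they fail with probability $1/\poly n$. For this reason, both Goodrich et al.~\cite{ghmt} and Bender et al.~\cite{iceberg} assume full randomness, and the latter ask whether the assumption can be dropped. Kuszmaul \cite{kus} avoids hash functions by randomizing a trie. The succinct form of his dictionary spends $O(\log n/\log\log n)$ extra bits per key and comes with no stability or cache guarantee.

For $w=\omega(\log n)$, Kuszmaul conjectures that a subpolynomial failure probability is impossible. Theorem \ref{thm:main} disproves this on the word RAM with division.

\paragraph{Our technique for explicit hashing: splitting by incidences.}
We give $O(1)$ fixed maps such that every set of keys can be partitioned into parts, each of which is spread thinly by one of the maps. Every value of every map selects its own random function. Any one of these functions may fail, but it is responsible for few keys. A martingale argument then bounds the number of keys that overflow.

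\paragraph{The optimal load factor.}
Earlier lower bounds \cite{dmpp,tiny} show that $\Omega(\log\log n)$ bits per key are needed to describe where the keys of a nearly full stable table are. They do not bound the load factor. An array of $n$ keys takes about $n\log n$ more bits than the set that it represents, and this slack can hold all the metadata of a constant-time table \cite{bkz}. Theorem \ref{thm:lower} is a cell-probe lower bound that allows every such encoding, as well as unlimited update time.

\paragraph{Our technique for the lower bound: measuring what a table forgets.}
The entropy of the array is bounded, so in the long run deletions must erase as much information as the operations bring in. We show that if queries are fast and metadata is scarce, then the rest of the array nearly determines a deleted key. Deletions then erase too little.

\paragraph{Using $o(1)$ extra bits per key.}
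The lower bound weakens if a fraction of about $\log\log n/\log n$ of the queries may be slow. Theorem \ref{thm:expected} exploits this. A small random subset of the keys, called \defn{carriers}, are placed so that their hash values spell out an index for all the other keys. Carriers are slow to find, but they are rare. The difficulty is that a carrier cannot be rewritten, and that the user decides how long it lives.

\subsection{Paper Outline and Conventions}

\begin{itemize}
\item Section \ref{sec:hash} constructs the hash function and proves an Iceberg Lemma for it.
\item Section \ref{sec:table} builds the resizable table.
\item Section \ref{sec:lower} proves the lower bound.
\item Section \ref{sec:expected} builds the table with $o(1)$ extra bits per key.
\item Section \ref{sec:related} discusses other related work.
\end{itemize}

We use a word RAM with $w$-bit words, multiplication, division, and a source of random words. A record is a one-word key; values of $O(1)$ words can be attached by widening the slots. The \defn{load factor} is the number of keys divided by the total number of words in use. The sequence of operations is fixed in advance and has polynomial length. It inserts only absent keys and deletes only present ones. A table \defn{fails} if one of its components exceeds its allotted resources, and it then stops. Logarithms are binary. Besides the inequalities of Azuma and McDiarmid, we use two probabilistic tools.

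\begin{fact}[Siegel \cite{siegel}, Thorup \cite{thorup}]\label{fact:hash}
For all constants $c,\gamma>0$ there are a constant $\gamma'>0$ and a random function between $O(\log N)$-bit strings with the following properties. It is generated in $O(N^\gamma)$ time and space and evaluated in constant time. Each of its values is uniform. Conditioned on an event of probability at least $1-N^{-c}$, its values are uniform and $N^{\gamma'}$-wise independent.
\end{fact}

\begin{fact}[Bellare and Rompel \cite{br}]\label{fact:tail}
Let $q\ge2$ be an integer, and let $X$ be a sum of $2q$-wise independent $[0,1]$-valued variables with $\E X\le\mu$. Then $\Pr[\,|X-\E X|\ge 8(\sqrt{q\mu}+q)\,]\le 2^{-q}$.
\end{fact}

\section{An Iceberg Lemma for Explicit Hash Functions}\label{sec:hash}

In this section and the next, $N$ is an upper bound on the number of keys, $0<\alpha<\beta<1$ are constants, and $\gamma=(\beta-\alpha)/4$. The hash function will occupy $O(N^\beta)$ words, and we aim for failure probability $2^{-N^\alpha}$. For now the keys lie in $[N^c]$ for a constant $c\ge 1$.

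\paragraph{Splitting a set without randomness.}
We use the following incidence theorem \cite{bkt,bgk}. For every $\kappa>0$ there is $\xi>0$ such that, for large primes $p$ and $p^\kappa\le M\le p^{2-\kappa}$, at most $M$ points and at most $M$ lines in $\mathbb F_p^2$ form at most $M^{3/2-\xi}$ incidences. The next lemma combines the point--line condenser of Zuckerman \cite{zuck}, which builds on Barak et al.~\cite{bkssw}, with repetition in the manner of Wigderson and Zuckerman \cite{wz}.

\begin{lem}\label{lem:split}
There are $d=O(1)$ maps $g_1,\dots,g_d:[N^c]\to[N^{\alpha+3\gamma}]$, computable in constant time, with the following property. Every set $Q$ of keys has a partition $Q_1,\dots,Q_d$ in which at most $|Q|/N^{\alpha+2\gamma}+N^\gamma$ keys of $Q_i$ share any one value of $g_i$.
\end{lem}
\begin{proof}
Let $r_0=\gamma/(2c)$ and $\zeta=\gamma/4$. Say that a subset of $[D]$ has rate $r$ if it has at least $D^r$ elements. Given $D=N^{\Theta(1)}$, choose a prime $p$ with $D\le p^3\le 8D$, and view elements of $[D]$ as triples $(u,v,z)\in\mathbb F_p^3$. Consider two maps into $[p^2]$: one sends the triple to the line $Y=uX+v$, and the other sends it to the point $(z,uz+v)$. Distinct triples give distinct incidences.

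Let $Q$ have rate $r\in[r_0,1-\zeta]$, and let $\sigma\le\zeta/2$. If both images of $Q$ have fewer than $p^{2(r+\sigma)}$ elements, then $|Q|\le p^{3r+3\sigma-2\xi r_0}$, where $\xi$ depends only on $r_0$ and $\zeta$. For a small enough constant $\sigma>0$ this contradicts $|Q|\ge D^r$. So one of the images has rate $r+\sigma$.

Compose a large constant number of these steps in all possible ways. This gives $O(1)$ \emph{basic} maps from $[N^c]$ to some $[D]$ with $N^{\Omega(1)}\le D\le N^{\gamma/2}$. Any $N^{\gamma/2}$ keys have at least $D^{1-\zeta}$ images under one of them.

Given $Q$, repeatedly remove at least $D^{1-\zeta}$ keys on which some basic map is injective, and assign these keys to that map. When fewer than $N^{\gamma/2}$ keys remain, assign them arbitrarily. Among the keys assigned to a map, each fiber of the map has size at most $|Q|/D^{1-\zeta}+N^{\gamma/2}$. Now apply the same procedure within each such fiber, for $j$ rounds in total, where $j=O(1)$ is minimal with $D^{j(1-\zeta)}\ge N^{\alpha+2\gamma}$. Every key is assigned to a $j$-tuple of basic maps, and we take these tuples as the $g_i$. The final fibers have size at most $|Q|/N^{\alpha+2\gamma}+2N^{\gamma/2}$, and the range has size $D^j\le D\cdot N^{(\alpha+2\gamma)/(1-\zeta)}\le N^{\alpha+3\gamma}$.
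\end{proof}

Each of the $O(1)$ primes is found by testing $N^{\alpha+2\gamma}$ random candidates. This takes $O(N^\beta)$ time and fails with probability less than $\exp(-N^{\alpha+\gamma})$.

\paragraph{The hash function.}
For $i\in[d]$ and $u\in[N^{\alpha+3\gamma}]$, draw independent functions $F_{i,u}$ from Fact \ref{fact:hash}, each with $O(N^\gamma)$ words and error probability $N^{-3}$. Define
\[
h(x)=\bigoplus_{i=1}^d F_{i,g_i(x)}(x).
\]
Sums of table entries selected by auxiliary maps are a standard device \cite{dw}; here the maps are deterministic and the entries are whole functions. For any $i$, and any fixing of the functions whose first index is not $i$, the function $h$ is $N^{\gamma'}$-wise independent conditioned on an event of probability at least $1-N^{-2}$.

\paragraph{Exposed keys.}
Let $N^\beta\le n\le 2N$. Partition the range of $h$ into \defn{cells}, each of measure at most $\mu/n$ under the uniform distribution, where $\mu\le N^{o(1)}$. Given $\theta\ge0$, say that a set $Q$ \defn{crowds} a cell if more than $|Q|\mu/n+\theta$ of its keys hash there. Suppose that $\eta\ge N^{-o(1)}$ bounds the probability that any fixed set of at most $n$ keys crowds any fixed cell under $(N^{\gamma'}/2)$-wise independent hashing.

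Fix a set $X$ of at most $n$ keys and, for each $x\in X$, a set $S_x\not\ni x$ of at most $n$ keys. One should think of $S_x$ as the contents of the table when $x$ arrived. The sets may overlap in any way. Call $x$ \defn{exposed} if its cell receives more than $\mu+(2d+1)\theta$ keys of $S_x$. The following is our counterpart of the Iceberg Lemma of \cite{iceberg}.

\begin{lem}\label{lem:iceberg}
With probability at least $1-\exp(-N^{\alpha+\gamma})$, only $O(\eta n)$ keys of $X$ are exposed.
\end{lem}
\begin{proof}
Let $f=2n/N^{\alpha+2\gamma}$. Call a set of at most $n$ keys \emph{thin} for $i$ if at most $f$ of its keys share any value of $g_i$. By Lemma \ref{lem:split}, every set of at most $n$ keys has a partition into $d$ thin sets.

First let $Q$ be thin for $i$, and let $\Lambda(Q)$ be the total measure of the cells that it crowds. Fix the functions whose first index is not $i$. Then $\E\Lambda(Q)\le\eta+N^{-2}\le2\eta$. If $f_u$ keys of $Q$ have $g_i$-value $u$, then changing $F_{i,u}$ changes $\Lambda(Q)$ by at most $2f_u\mu/n$. Since $\sum_u f_u^2\le fn$, McDiarmid's inequality gives
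\begin{equation}\label{eq:crowd}
\Pr[\Lambda(Q)>3\eta]\le\exp\!\big(-\Omega(\eta^2n/(\mu^2f))\big)\le\exp(-N^{\alpha+2\gamma-o(1)}).
\end{equation}

By partitioning $X$, we may assume that it is thin for some $i$. Split $S_x$ into $S_x^<$, $S_x^=$, and $S_x^>$, according to how the $g_i$-value of a key compares with $g_i(x)$. Split each of $S_x^<$ and $S_x^>$ further into $d$ thin sets. If $x$ is exposed, then one of these $2d+1$ sets crowds its cell.

Reveal the functions whose first index is not $i$, and then reveal $F_{i,1},F_{i,2},\dots$ in order. Let $I_x$ indicate that the cell of $x$ is crowded by a thin part $Q$ of $S_x^<$ with $\Lambda(Q)\le3\eta$. Just before $F_{i,g_i(x)}$ is revealed, the hashes of $S_x^<$ are known and $h(x)$ is uniform, so $I_x$ has conditional mean at most $3d\eta$. Just afterwards, $I_x$ is known. Each function accounts for at most $f$ of the indicators. By Azuma's inequality, $\sum_x I_x\le(3d+1)\eta n$ except with probability $\exp(-\Omega(\eta^2n/f))$.

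Revealing the functions in the opposite order handles $S_x^>$. For $S_x^=$, the only relevant function with first index $i$ is $F_{i,g_i(x)}$. Over the choice of this function, $S_x^=$ crowds the cell of $x$ with probability at most $\eta+N^{-3}$, as one sees by conditioning on $h(x)$. So Azuma's inequality applies again. A union bound over these three events and $O(n)$ instances of \eqref{eq:crowd} finishes the proof.
\end{proof}

\section{A Resizable Table for Every Word Size}\label{sec:table}

Assume $\log N\le w\le N^{o(1)}$. Let $b$ be a power of $16$ between a large constant and $w^2/\log w$, and put $s=\sqrt b$ and $A=b^{5/4}$. In this section $n$ denotes the larger of $N^\beta$ and the current number of keys. Until Section \ref{sec:long}, each record is identified by an $O(\log N)$-bit key that can be computed from it in constant time.

We keep the bins, routing tables, floating counters, and backyard of \cite{iceberg}, as well as its model in which memory is allocated and freed in contiguous pieces. For resizing, we double one of $s$ subtables at a time, as Maier, Sanders, and Walzer do \cite{msw}, and we rebalance through a small directory.

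\subsection{Layout and Resizing}

\paragraph{The layout.}
The front yard consists of $s$ \defn{chunks}. A chunk is an array of \defn{bins}, and a bin occupies $b$ aligned words. For some power of two $E$ and some $0\le j<s$, the first $j$ chunks have $2E$ bins and the others have $E$.

Split $h(x)$ into an \defn{atom} in $[A]$, a fingerprint of $3\log b$ bits, and a position of $\lceil\log N\rceil$ bits. A directory assigns each atom to a chunk, its owner. The number of atoms that a chunk owns is proportional to its size, up to an error of $1$. The bin of $x$ lies in the owner of its atom, and its index is the position of $x$ modulo the size of that chunk. The chunk sizes and the directory together form a \defn{layout}.

A bin has room for $O(A/s)$ \defn{routing tables}, and the directory assigns one of them to each atom of the chunk. A routing table holds up to $C_0b^{1/4}$ pairs of a fingerprint and a slot number, where $C_0$ is a large constant and the fingerprints are distinct. It fits in $O(1)$ words, so it can be searched and updated in constant time by word-parallel comparison \cite[Section 3]{iceberg}. A bin also has a counter and the head of a list threaded through its free slots. Its metadata takes $O(1+b\log b/w)=O(\sqrt{b\log b})$ words, and its other words are slots.

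\paragraph{Operations.}
A bin \defn{rejects} a new key if it has no free slot, if the key's routing table is full, or if that table already contains the key's fingerprint. A rejected key goes to the backyard. It is counted in the counter of the rejecting bin for as long as it stays there, and it keeps a pointer to this bin. A query or deletion checks the one slot named by its routing table, and it checks the backyard only if the counter is nonzero.

The backyard is an array with room for $\Theta(n/b^2)$ records, which do not move. It is indexed by the dictionary of Kuszmaul \cite{kus}. For any constant $\eps>0$, that dictionary stores $m$ keys and values of $O(\log m)$ bits in $O(m)$ words, and it takes constant time for initialization and for each operation. It uses only a stream of random bits, and it fails with probability $O(2^{-m^{1-\eps}})$ per operation.

\paragraph{When to resize.}
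Let $m_1<m_2<\cdots$ be the possible numbers of bins, starting from $m_1=\Theta(N^\beta/b)$. Consecutive values have ratio between $1+1/(2s)$ and $1+1/s$. Put
\[
n_i=\big\lfloor\big(b-C_1\sqrt{b\log b}\big)m_i\big\rfloor,
\]
where $C_1$ is large in terms of $C_0$, and take $m_1$ large enough that $n_1\ge N^\beta$. A table with $m_i$ bins grows to $m_{i+1}$ bins when the number of keys reaches $n_{i+1}$. If $i>1$, it shrinks to $m_{i-1}$ bins when that number falls to $n_{i-1}$.

A resize will last at most $n_i/(10s)$ operations, so resizes never overlap. While a layout with $m_i$ bins is in use, there are at most $n_{i+2}$ keys. The same bound holds for the set of all keys that are present at some point of a resize to or from this layout.

\paragraph{How to resize.}
A resize replaces one chunk by a new chunk of twice or half its size. Write $E$ for the smaller of the two sizes. The share of every other chunk changes by $O(A/s^2+1)$ atoms. We reassign atoms so that each surviving chunk either only gains atoms or only loses them. Counting those of the replaced chunk, $O(A/s)$ atoms change owner.

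A \defn{column} consists of the $O(s)$ bins with a given index modulo $E$. The old and new bins of a key lie in the same column. The resize has three phases.
\begin{enumerate}
\item Initialize the new chunk, the new directory, and a new backyard. All later insertions use these.
\item For each column in turn, load its bins into the cache. Empty the old routing tables of the atoms that change owner, and reinsert their records.
\item Scan the old backyard and reinsert its records. Then free it and the replaced chunk.
\end{enumerate}
Meanwhile, a key whose atom changes owner is looked up in both of its bins and in both backyards. For other keys, a nonzero counter leads to both backyards.

A column contains $O(A/s)$ routing tables to be emptied, and hence $O(b)$ records to be moved. We give every column the same fixed time allowance of $O(b)$, so the three phases follow a fixed schedule of length $O(n/s)$. The resize first waits for a uniformly random number of operations, at most $n_i/(20s)$. It then executes the schedule at constant speed over at most $n_i/(20s)$ operations.

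\begin{lem}\label{lem:backyard}
At any given time, the backyards hold $O(n/b^2)$ records with probability $1-O(\exp(-N^{\alpha+\gamma}))$.
\end{lem}
\begin{proof}
Fix the waiting times. For a layout with $m_i$ bins, we apply Lemma \ref{lem:iceberg} with $n_{i+2}$ in place of $n$ and with $\eta=b^{-2}$, to three partitions of the range of $h$.
\begin{itemize}
\item The cells are the bins. Here $\mu\le b-(C_1-1)\sqrt{b\log b}$, and Fact \ref{fact:tail} allows $\theta=\Theta(\sqrt{b\log b})$.
\item The cells are the routing tables. Here $\mu\le2b^{1/4}$, and Fact \ref{fact:tail} allows $\theta=b^{1/4}$.
\item The cells are the pairs of a routing table and a fingerprint. Here $\mu\le b^{-2}$, and a union bound allows $\theta=0$.
\end{itemize}
Suppose that $x$ is rejected outside a resize. If $C_0$ and $C_1$ are large enough, then $x$ is exposed in one of these partitions, where $S_x$ is the set of keys present when $x$ was inserted.

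For a rejection during a resize, let $S_x$ consist of all other keys that are present at some point of that resize. This set does not depend on $h$. No chunk both gains and loses atoms, so $x$ and the contents of the rejecting bin all belong to one bin of the old layout, or all to one bin of the new layout. A routing table always holds keys of a single cell. Thus $x$ is exposed for one of the two layouts.

Every resize empties the old backyard. So each record now in a backyard was rejected during the last completed resize, or at its insertion after that resize, or during the current resize. Hence $O(1)$ applications of Lemma \ref{lem:iceberg}, with $X$ a fixed subset of the current keys, cover all of them.
\end{proof}

\begin{lem}\label{lem:cache}
Suppose that the line size is a multiple of $b$, and that the cache holds the description of $h$, the directories, and $O(s)$ further lines. Then each operation incurs $1+O(1/s)$ cache misses in expectation.
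\end{lem}
\begin{proof}
An operation incurs $O(1)$ misses in any case, so we may condition on $h$ being $N^{\gamma'}$-wise independent. Consider an operation on $y$. Its atom is changing owner with probability $O(1/s)$. Otherwise it leaves its bin only if a key $x$ of that bin, possibly $y$ itself, is exposed in one of the instances in the proof of Lemma \ref{lem:backyard}.

The key $y$ is exposed with probability $O(b^{-2})$. A key $x\ne y$ shares a bin with $y$ with probability $O(b/n)$, and it shares a cell of the third partition with probability $O(b^{-2}/n)$. Outside the latter event, $x$ is exposed only if $S_x\setminus\{y\}$ crowds one of its cells. Given $h(x)$ and $h(y)$, this has probability $O(b^{-2})$. Summing over $x$ gives $O(1/b)$.

It remains to count the misses of the resizing work. Apart from rejections in the second phase, misses occur at only $O(n/b)$ fixed steps of the schedule. Because of the random wait, a given operation executes one of these steps with probability $O((n/b)/(n/s))=O(1/s)$. Finally, the $O(1)$ columns on which an operation works are independent of $h$. A column receives $O(sb)$ keys in expectation, so it contains an exposed key with probability $O(sb\cdot b^{-2})=O(1/s)$.
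\end{proof}

\subsection{Long Keys}\label{sec:long}

The usual reduction to $O(\log N)$-bit keys fails with probability $1/\poly N$. We improve it by evaluating a polynomial of growing degree with a single division, a trick due to Bshouty (see \cite{lz}).

\begin{lem}\label{lem:long}
Let $j=\lceil(w/\log N)^{1/3}\rceil+1$, and let $c$ be an integer constant. There is a random map from words to $O(\log N)$-bit \defn{signatures}, stored in $O(1)$ words and evaluated in constant time, with the following property. For any set $W$ of at most $N^c$ words, with probability at least $1-2N^{-j}$, fewer than $2j$ words of $W$ share their signature with another word of $W$.
\end{lem}
\begin{proof}
First map $x$ to an $L$-bit number $x'$ by universal hashing, where $L=(j+2c+2)\lceil\log N\rceil$. This is injective on $W$ except with probability $N^{-j-1}$. Find a prime $p\in(2^L,2^{L+1})$; in $\poly w$ time this fails with probability at most $N^{-j-1}$. Let $P$ be an integer polynomial with $2j$ independent uniform coefficients in $[0,p)$. The signature of $x$ is $(P(x')\bmod p)\bmod N^{2c+2}$.

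The signatures are $2j$-wise independent, and each value has probability at most $N^{-2c-1}$. If $2j$ words are involved in collisions, then some $j$ colliding pairs form a forest. This has probability at most $N^{2cj}N^{-(2c+1)j}=N^{-j}$.

To evaluate $P$, let $T=2p^{2j}$ and store the integer $P(T)$. It has $O(j^2L)=O(w)$ bits. Since $T\equiv x'\pmod{T-x'}$ and $0\le P(x')<p^{2j}<T-x'$, we have $P(x')=P(T)\bmod(T-x')$.
\end{proof}

We run the table with signatures as keys and the original words as records. A new word whose signature is already in the table goes to a cached stash of $2j$ slots. The stash is indexed by a dynamic fusion tree, which handles $w^{O(1)}$ keys in deterministic constant time \cite{pt}. Once the signature map is fixed, the table sees a fixed sequence of operations, and its analysis applies unchanged.

\begin{thm}\label{thm:main}
Fix constants $0<\alpha<\beta<1$. Let $\log N\le w\le N^{o(1)}$, and let $b$ be a power of $16$ between a large constant and $w^2/\log w$. There is a hash table for up to $N$ keys that is initialized in $O(N^\beta)$ time, assumes no ideal hash functions, and has the following guarantees on any sequence of $\poly N$ operations. Here $n$ is the larger of $N^\beta$ and the current number of keys.
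\begin{itemize}
\item \textbf{Time.} Every operation takes constant time.
\item \textbf{Cache.} If the line size $B$ is a multiple of $b$, then a cache of $O(N^\beta+\sqrt b\,B)$ words suffices for each operation to incur $1+O(1/\sqrt b)$ misses in expectation.
\item \textbf{Space.} The table occupies $\big(1+O(\sqrt{(\log b)/b})\big)n+O(N^\beta)$ words.
\item \textbf{Stability.} Records move only during resizes. A resize lasts $O(n/\sqrt b)$ operations, and the number of keys changes by $\Omega(n/\sqrt b)$ between the starts of consecutive resizes.
\item \textbf{Failure probability.} The table fails with probability at most $N^{-(w/\log N)^{1/3}}$. If $w=O(\log N)$, this improves to $2^{-N^\alpha}$.
\end{itemize}
\end{thm}
\begin{proof}
Time and stability hold by construction, and Lemma \ref{lem:cache} gives the cache bound. The bins take $(1+O(1/s))bm_i$ words, including the extra chunk during a resize. The choice of the thresholds $n_i$ turns this into the claimed space bound. The backyards add $O(n/b^2)$ words, and everything else adds $O(N^\beta)$.

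If $w=O(\log N)$, we use no signatures. The backyard has capacity at least $N^{\beta-o(1)}$, so its dictionary fails with probability $O(\exp(-N^{\alpha+\gamma}))$ per operation. Lemma \ref{lem:backyard} and a union bound over the sequence give $2^{-N^\alpha}$. For general $w$, add the error of Lemma \ref{lem:long}, applied to the set of all keys in the sequence.
\end{proof}

\begin{cor}
With $b=\Theta(w^2/\log w)$, the load factor is $1-O(\log w/w)$ whenever the number of keys is at least $wN^\beta$.
\end{cor}

\begin{rmk}
The term $N^\beta$ in the cache size is the description of the hash function, which \cite{iceberg} also assumes to be cached. The constant $\alpha$ cannot be replaced by $1-o(1)$ when $w=2\lceil\log N\rceil$. Otherwise a union bound over operation sequences, as in \cite{kus}, would give a deterministic constant-time dictionary for $m=N^{1-o(1)}$ keys in $m^{1+o(1)}$ words. Yingchareonthawornchai and Zuzic \cite[Theorem 6.6]{yz} show that a deterministic dictionary with $m^{1+\eps}$ words of $2\lceil\log m\rceil$ bits needs $\Omega(\log\log(1/\eps))$ amortized time.
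\end{rmk}

\section{The Optimal Load Factor of a Stable Table}\label{sec:lower}

\paragraph{The model.}
The memory has $n+R\le2^w$ cells, where $R=\delta n\ge1$, and the universe has $2n\le2^w$ keys. A larger universe only makes the task harder. Each key is stored verbatim in one cell from its insertion to its deletion. The other cells may hold anything. Updates take unlimited time, and all operations have free access to a random tape.

A query for a present key must report its cell. At the cost of one probe, we assume that it also probes this cell. Suppose that every such query makes more than $t$ probes with probability at most $\rho$. We want a lower bound on $t\delta$, so we may assume $t\delta<1/2$. Then $R<n/2$ and $t<n/2$.

\paragraph{The workload.}
Insert $n$ keys, and then proceed in \defn{epochs}. An epoch chooses $R$ present keys and $R$ absent keys uniformly at random. It deletes the former and inserts the latter, alternating between the two. The size is always $n-1$ or $n$, so a resizable table has no reason to resize.

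\paragraph{Notation.}
All entropies are conditioned on the random tape. At the start of an epoch, let $Y$ be the set of the $n$ pairs (cell, key). Let $Z$ give the addresses and contents of the other cells, so that $H(Z)\le2Rw$. List $Y$ in uniformly random order as $(a_1,x_1),\dots,(a_n,x_n)$. For $V\subseteq[n-1]$, let $C_V$ consist of $V$, the pairs indexed by $V$, and the address $a_n$. With $m=n-R$, define
\[
e=H(x_n\mid C_{[m]}).
\]
This is the uncertainty about the key in a given cell when almost all other records are known.

\begin{lem}\label{lem:forget}
In one of the first $O(\delta^{-1}\log n)$ epochs, $e\ge\log(1/\delta)-3$.
\end{lem}
\begin{proof}
We may take $x_{m+1},\dots,x_n$ to be the keys that the epoch deletes. Let $Y'$ be the set of pairs after the epoch. Together, $Y$ and $Y'$ determine the deleted and the inserted keys, so $H(Y'\mid Y)\ge2\log\binom nR$.

Given $Y'$, we describe $Y$ in three stages. First, specify the surviving pairs, using $\log\binom nR$ bits. Second, specify which of the other $2R$ cells held deleted keys, using $2R$ bits. Third, specify the keys in these cells. Given the first two stages, the random orders of the surviving pairs and of these cells are independent of $Y$. So the entropy of the third stage is at most
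\[
H\big(x_{m+1},\dots,x_n\mid a_{m+1},\dots,a_n,(a_j,x_j)_{j\le m}\big)\le Re,
\]
by subadditivity and symmetry. Therefore
\[
H(Y')-H(Y)=H(Y'\mid Y)-H(Y\mid Y')\ge\log\binom nR-2R-Re\ge R\big(\log(1/\delta)-2-e\big).
\]
An epoch that violates the claimed bound raises $H(Y)$ by at least $R$. But $H(Y)\le(n+R)\log(2n+1)$ at all times.
\end{proof}

\paragraph{The difficulty in bounding $e$ from above.}
A fast query for $x_n$ leads to $a_n$, and few other queries do. So a decoder who can simulate that query knows $x_n$ up to $O(t)$ candidates. Simulating queries on a partly hidden array is the idea behind lower bounds for inverting permutations \cite{yao,gol}. Our decoder, however, does not know $Z$. We can share the cost of $Z$ among $\Theta(n/t)$ hidden keys, but then the simulation fails with constant probability, and a failure costs $\log n$ bits. The next proof hides this larger set only as a thought experiment, and it pays for failures only on the smaller set of $R$ keys.

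\begin{lem}\label{lem:remember}
In every epoch, $e\le\log t+(\rho+t\delta)\log(2n)+16t\delta w+7$.
\end{lem}
\begin{proof}
By symmetry and the chain rule,
\[
\sum_{i=0}^{n-1}I(x_n;Z\mid C_{[i]})=\sum_{i=0}^{n-1}I\big(x_{i+1};Z\mid a_{i+1},(a_j,x_j)_{j\le i}\big)\le H(Z).
\]
So some $i\in[m-n/(4t),m]$ contributes at most $8t\delta w$. Let $V$ be an independent uniform $i$-subset of $[m]$. By symmetry again,
\begin{equation}\label{eq:info}
I(x_n;Z\mid C_V)\le8t\delta w.
\end{equation}

Let $G$ be the event that the query for $x_n$ makes at most $t$ probes, none of them to $a_{m+1},\dots,a_{n-1}$. Its probability $p$ is at least $1-\rho-t\delta$. The lemma is trivial if $p=0$. Otherwise,
\begin{equation}\label{eq:one}
e\le1+(\rho+t\delta)\log(2n)+p\,H(x_n\mid C_{[m]},G).
\end{equation}

When $G$ occurs, let $\Gamma$ be the set of $j\in[m]$ for which $a_j$ is probed, padded to size exactly $t$ with the smallest unused indices. Let $G'$ be the event that $G$ occurs and $\Gamma\subseteq V$. Every $t$-subset of $[m]$ lies in $V$ with the same probability $\kappa$, and $\kappa\ge1-t(m-i)/m\ge1/2$. Hence all variables other than $V$ have the same joint law given $G'$ as given $G$. Given these variables and $G'$, the set $V$ is uniform on a $\kappa$ fraction of the $i$-subsets. So $I(x_n;V\mid C_{[m]},G')\le\log(1/\kappa)\le1$, and
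\begin{equation}\label{eq:two}
H(x_n\mid C_{[m]},G)=H(x_n\mid C_{[m]},G')\le1+H(x_n\mid C_{[m]},V,G')\le1+H(x_n\mid C_V,G').
\end{equation}

Conditioning on the indicator of $G'$ raises a mutual information by at most one bit. Since $\Pr[G']\ge p/2$, inequality \eqref{eq:info} implies
\begin{equation}\label{eq:three}
p\,I(x_n;Z\mid C_V,G')\le16t\delta w+2.
\end{equation}

Finally, let $L$ be the set of keys in the universe whose query reaches $a_n$ within $t$ probes, having previously probed only cells whose contents are given by $Z$ and $C_V$. The set $L$ is determined by $Z$, $C_V$, and the tape, and it contains $x_n$ when $G'$ occurs. Given $Y$, $Z$, and the tape, the address $a_n$ is uniform among $n$ cells. Thus $\E|L|\le2n\cdot t/n=2t$. By Jensen's inequality,
\begin{equation}\label{eq:four}
p\,H(x_n\mid C_V,Z,G')\le p\log\E[\,|L|\mid G'\,]\le p\log(4t/p)\le\log t+3.
\end{equation}
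The left sides of \eqref{eq:three} and \eqref{eq:four} add up to $p\,H(x_n\mid C_V,G')$. Substituting into \eqref{eq:two} and \eqref{eq:one} proves the lemma.
\end{proof}

\begin{thm}\label{thm:lower}
Consider a stable table that holds $n$ keys in $(1+\delta)n$ cells of $w$ bits, with $\delta\ge1/n$, and that supports all sequences of $O(n\log n)$ insertions and deletions.
\begin{itemize}
\item If each successful query makes more than $t$ probes with probability at most $\frac{\log w}{4\log(2n)}$, then $\delta=\Omega\big(\frac{\log w}{tw}\big)$.
\item If each successful query makes at most $\bar t$ probes in expectation, and $w\le n$, then $\delta=\Omega\big(\frac{\log^2w}{\bar t\,w\log n}\big)$.
\end{itemize}
\end{thm}
\begin{proof}
Lemmas \ref{lem:forget} and \ref{lem:remember}, together with $\log(2n)\le w$, give
\[
\log\frac1{t\delta}\le\frac14\log w+17t\delta w+10.
\]
So either $t\delta\ge w^{-1/2}$ or $17t\delta w\ge\frac14\log w-10$. This proves the first claim. The second follows from Markov's inequality with $t=\lceil4\bar t\log(2n)/\log w\rceil$.
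\end{proof}

Thus the load factor in Theorem \ref{thm:main} is optimal. For expected constant time and $w=\Theta(\log n)$, the bound is only $\delta=\Omega((\log\log n/\log n)^2)$. The next section shows that the exponent $2$ is correct.

\section{Reducing the Extra Bits Per Key to $o(1)$}\label{sec:expected}

In this section $n$ is a fixed capacity and $(1+\Omega(1))\log n\le w\le O(\log n)$. Fix $0<\eps<1$, and set
\[
\ell=\log n,\qquad \varphi=\ell^{-1+\eps/2},\qquad \lambda=\ell^{\eps/4}.
\]
A $\varphi$ fraction of the keys will be carriers. Our budget for everything other than keys is $O(\varphi^2n)$ words. In particular, we can afford any structure of $O(\varphi n\log\ell)$ bits.

All hash functions are independent instances of Fact \ref{fact:hash} with $O(\sqrt n)$ words each, and we condition on their being $n^{\Omega(1)}$-wise independent. Auxiliary dictionaries use chaining. Auxiliary arrays are cleared in constant time by lazy initialization, at a constant factor in space. We write w.h.p.\ for probability $1-1/\poly n$. A w.h.p.\ claim without further justification is an instance of Fact \ref{fact:tail} with $q=O(\ell)$, followed by a union bound over polynomially many events. We ignore rounding.

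\subsection{Keeping the Table Full}

Write a word as $(u,z)$, where $u$ has $\lceil\ell\rceil+2$ bits. Call it \defn{reserved} if $z$ equals a hash of $u$. There is exactly one reserved word for each $u$. W.h.p.\ only $n^{1-\Omega(1)}$ of the user's keys are reserved at any time, and we keep these in a separate chained table. We use $n$ reserved words as dummy keys. The others let us write a number below $2n$ into an empty slot while marking the slot as empty.

Initialization inserts dummies $1,\dots,n$. After that, a user insertion replaces the highest dummy present, and a user deletion replaces the key by the lowest dummy absent. So the table undergoes a sequence of \defn{steps}. Each step is an insertion, preceded by a deletion unless it is among the first $n$. We fix the reserved words, which fixes this sequence.

For times $a\le b$, let $r(a,b)$ be the number of keys present after step $b$ whose latest insertion came after step $a$. We use three properties.
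\begin{enumerate}
\item[(R1)] With each step, $r(a,\cdot)$ grows by $0$ or $1$. In particular, it never decreases.
\item[(R2)] $r(a,c)\le r(a,b)+r(b,c)$ for $a\le b\le c$.
\item[(R3)] At most $r(a,b)$ of the keys present at time $a$ are deleted by time $b$.
\end{enumerate}
The first holds because every step inserts a key, and the third because the size never drops. Property (R1) is what makes carriers reliable: once the table holds many keys that are younger than some piece of data, it always will.

The table estimates $r$ by sampling. It stores the time of each insertion with probability $n^{-1/2}$, until that key is deleted. Scaling up the count of sampled keys gives an estimate $\hat r$, and w.h.p.\ $|\hat r(a,b)-r(a,b)|\le n^{4/5}$ for all $a\le b$. We fix a sample with this property. For $O(1)$ times $a$, the value $\hat r(a,\text{now})$ is maintained in constant expected time per step.

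\subsection{An Index That Is Rarely Rewritten}

\paragraph{Ordinary keys.}
A hash function declares each key a carrier with probability $\varphi$, and \defn{ordinary} otherwise. Each key $x$ also hashes to one of $n/\ell^{10}$ bins, $\bin(x)$, and to a fingerprint $\fp(x)$ of $11\log\ell$ bits. A bin has $(1-\varphi)\ell^{10}+\ell^6$ ordinary slots and $\varphi\ell^{10}+\ell^6$ carrier slots.

An ordinary key takes an ordinary slot of its bin, from a free list threaded through the empty slots. W.h.p.\ one is available. Its \defn{entry} is the triple of its bin, its fingerprint, and its slot number. Relative to the bin, an entry takes $O(\log\ell)$ bits. Let $\mathcal E_a$ be the set of entries after step $a$, and let $D(a,b)=\mathcal E_a\sd\mathcal E_b$. We represent $\mathcal E_{\rm now}=D(0,\text{now})$ by $O(1)$ such differences, in the spirit of the logarithmic method \cite{bs}.

\paragraph{Epochs and objects.}
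Let $k=O(1)$ be minimal with $\lambda^{-k}\le\varphi$, and let $c_i=n\lambda^{i-k}$. Then $n/\ell\le c_0\le\varphi n$. Group the steps into \defn{rounds} of $\sqrt n$ steps, and group the rounds into nested \defn{epochs} as follows.
\begin{itemize}
\item A $0$-epoch that starts at $a$ ends with the first round after which $\hat r(a,\text{now})\ge c_0$.
\item For $0<i<k$, an $i$-epoch that starts at $a$ ends with the first $(i-1)$-epoch after which $\hat r(a,\text{now})\ge c_i$.
\item There is a single $k$-epoch, which starts at $0$.
\end{itemize}
By (R2) and induction on $i$, we have $r(a,b)\le2c_i$ throughout an $i$-epoch that starts at $a$.

We store the differences for the current and the previous $0$-epoch in two \defn{buffers}. When an $(i-1)$-epoch ends at time $b$, we create the \defn{level-$i$ object} $D(a',b)$, where $a'$ is the start of the enclosing $i$-epoch. Creating an object only gives it a name. At each level $1\le i\le k$ we \defn{retain} the two newest objects, and the newest object that spans a complete $i$-epoch. The retained objects occupy $3k$ \defn{registers}, three for each level.

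\paragraph{Pages.}
For level $i$, divide the fingerprints of each bin into a power-of-two number of equal intervals, called blocks, so that there are $\Theta(c_i/\ell)$ blocks in total. Buffers use the blocks of level $0$. The blocks of each level refine those of lower levels. By (R3), the entries of a level-$i$ object or buffer come from two fixed sets of at most $2c_i$ keys. So w.h.p.\ every block has $O(\ell)$ entries.

A \defn{page} is a string of $\ell/10$ bits. A block of an object is written in sorted order on $O(\log\ell)$ pages, and one more page lists the first fingerprint on each of them. Thus a level-$i$ object has $P_i=\Theta(c_i\log\ell/\ell)$ pages, equally many for each bin.

Lookup tables of size $O(\sqrt n)$ let us search a page, or merge two pages, in constant time. Given access to its pages, we can therefore list the $j$ entries of an object with a given bin and fingerprint in time $O(1+j)$. We can also filter $O(1)$ blocks, sort them, and take their symmetric difference in $\poly(\log\ell)$ time.

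A block of a buffer is a chained hash table on the low fingerprint bits, packed into $O(\ell)$ fields of $O(\log\ell)$ bits. Entries are found, added, and removed in constant expected time. The buffers take $O(c_0\log\ell)$ bits, so they fit in our budget. The objects do not fit; their pages will be stored in carriers.

\paragraph{Sealing.}
A level-$i$ object created at time $b$ is \defn{ripe} from the first time at which $\hat r(b,\text{now})\ge c_{i-1}/2$. We then compute its pages one by one, doing constant work per step. When this scan ends, the object is \defn{sealed}. Section \ref{sec:carriers} ensures that each page of a sealed retained object can be read in constant expected time.

\begin{lem}\label{lem:index}
Every object is sealed before the next object of its level is created. Every retained level-$i$ object is a symmetric difference of $O(1)$ buffers and sealed retained objects of level at most $i$, so each of its pages can be computed with $\poly(\log\ell)$ work. The set $\mathcal E_{\rm now}$ is such a symmetric difference as well, with $i=k$.
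\end{lem}
\begin{proof}
We use induction on time and level. Consider the object created when the $(i-1)$-epoch $(a,b]$ ends, and write it as
\[
D(a',b)=D(a',a)\sd D(a,b).
\]
The first term is empty or is the previous level-$i$ object, which is sealed. The second is the previous buffer if $i=1$. Otherwise it is the newest object that spans a complete $(i-1)$-epoch. Both terms are kept until the next $(i-1)$-epoch ends. This gives the claimed representation until then.

The scan needs $P_i\poly(\log\ell)=o(c_{i-1})$ work. By (R1) and the accuracy of $\hat r$, at least $c_{i-1}/4$ steps pass between ripening and the end of that epoch. So the object is sealed in time, after which it represents itself.

Finally, let $a_i$ be the start of the current $i$-epoch. Then $\mathcal E_{\rm now}$ is the symmetric difference of the buffer $D(a_0,\text{now})$ and the sets $D(a_i,a_{i-1})$. Each of these sets is empty or is the newest object of its level.
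\end{proof}

To find an ordinary key $x$, list the entries with its bin and fingerprint in all buffers and sealed retained objects, and inspect the slots that they name. There are $O(1)$ such entries in expectation. An insertion or deletion of $x$ toggles one entry in the current buffer.

\subsection{Storing Pages in Carriers}\label{sec:carriers}

As in partner hashing \cite{bkz}, we read data from the hash of the key that occupies a slot. Partner hashing writes such data by swapping keys. We must instead wait until a suitable key arrives.

\paragraph{Making copies.}
A \defn{page address} $p$ is a register together with a page number, and it belongs to the bin that the page describes. Let $g$ and $\pad$ be hash functions with $\ell/10$-bit outputs. The \defn{code} of $p$ is the content of the page XORed with $\pad(p)$, where an empty register has all-zero pages. Codes do not change during a round. Let $\nu$ be the distribution that picks a uniform register and then a uniform page of it. The bin of a sample from $\nu$ is uniform.

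During each round we draw $4\varphi\sqrt n$ independent samples from $\nu$, compute their codes, and file them in one list per code. By Lemma \ref{lem:index} this is $o(\sqrt n)$ work, which we spread over the round. The lists are used in the following round; those for the first round are made at initialization.

A new carrier $y$ takes the next address $p$ from the list for code $g(y)$. If $y$ was already inserted in this round, it reuses its earlier address instead. It is placed in a free carrier slot of the bin of $p$. If the sampled object is still retained, then $y$ is a \defn{copy} of the page: the content of the page is $g(y)\oplus\pad(p)$.

\paragraph{Reading pages.}
The copies of a page form a circular doubly linked list, and each page address has a head pointer to its list. Each carrier slot records its page address. All of these pointers stay within a bin, so they take $O(\varphi n\log\ell)$ bits in total. When a carrier is deleted, we unlink its slot, and we update the head if it points there.

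Each register also has a \defn{rescue dictionary}. It stores exactly those pages that the sealing scan has passed and that have no copy. The scan supplies the content of a page that has no copy when it is passed. If the last copy is deleted later, then that carrier supplies the content. So every page of a sealed object can be read from a copy or from the rescue dictionary. When an object is dropped, we clear its head pointers and its rescue dictionary, and its old lists become unreachable.

\begin{lem}\label{lem:carriers}
W.h.p.\ no list of samples runs out, no bin runs out of carrier slots, and no rescue dictionary holds more than $n/\ell^3$ pages.
\end{lem}
\begin{proof}
Let $K=n^{1/10}$ be the number of codes. The contents of the pages do not depend on $g$, on $\pad$, or on the samples. Every address has $\nu(p)\le\poly(\ell)/n$. So w.h.p.\ over $\pad$, every code has $\nu$-measure $(1\pm n^{-1/3})/K$ in every round. Then w.h.p.\ every list receives at least $3\varphi\sqrt n/K$ samples, while at most $2\varphi\sqrt n/K$ distinct carriers draw on it. This proves the first claim.

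For the other claims, fix all hash functions except $g$, and extend each round's sequence of samples indefinitely. This changes nothing unless a list runs out. Each list now consists of independent draws from $\nu$ conditioned on its code. The carriers present at a given time are distinct keys, so their $g$-values are uniform and $n^{\Omega(1)}$-wise independent. Their addresses are therefore $n^{\Omega(1)}$-wise independent, and each equals any given $p$ with probability $(1\pm2n^{-1/3})\nu(p)$.

W.h.p.\ there are at most $\varphi n+n^{2/3}$ carriers. So a bin receives at most $\varphi\ell^{10}+1$ of them in expectation, and the second claim follows from Fact \ref{fact:tail}.

Now consider a time at which a level-$i$ object, created at time $b$, is ripe and retained. By (R1), $r(b,\text{now})\ge c_{i-1}/3$. Discard the keys inserted in the first round after $b$. W.h.p.\ at least $\varphi c_{i-1}/4$ of the remaining keys are carriers, and their addresses were sampled while the object existed. Hence the expected number of copies of each page is
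\[
\Omega(\varphi c_{i-1}/P_i)=\Omega\big(\varphi\ell/(\lambda\log\ell)\big)\ge\ell^{\eps/8}.
\]
By Fact \ref{fact:tail}, any $\ell$ given pages all lack copies with probability $2^{-\Omega(\ell^{1+\eps/8})}$. Let $u=n/\ell^3$. Counting $\ell$-subsets of pages, the probability that $u$ pages lack copies is at most
\[
\binom{P_i}{\ell}\binom{u}{\ell}^{-1}2^{-\Omega(\ell^{1+\eps/8})}\le\big(\poly(\ell)\cdot2^{-\Omega(\ell^{\eps/8})}\big)^\ell=n^{-\omega(1)}.\qedhere
\]
\end{proof}

\subsection{Finding Carriers}

A carrier may be in any bin, and we cannot afford a full pointer to it. We find it by inverting a permutation, using a dynamic form of the shortcuts of Hellman \cite{hellman} and Munro et al.~\cite{mrrr}.

\begin{lem}\label{lem:invert}
Let $f$ be a permutation of $[m]$, initially the identity, that can be evaluated in constant time, and let $2\le\tau\le\sqrt m$. With $O(m/\tau)$ additional words, we can compute $f^{-1}(v)$, and we can handle an exchange of two values of $f$, in $O(\tau)$ expected time.
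\end{lem}
\begin{proof}
A cycle of length less than $\tau$ forms one \emph{short} segment. Every other cycle is cut into \emph{long} segments with lengths in $[\tau,2\tau)$. A dictionary maps the last element of each long segment to the predecessor of its first element. Starting at $v$, follow $f$ until the walk returns to $v$ or meets an element of the dictionary. In either case we can then list the segment of $v$, with the predecessor of each element, in $O(\tau)$ time.

To exchange $f(a)$ and $f(a')$, first dissolve the segments of $a$ and $a'$, and then make the exchange. The dissolved elements form $O(1)$ paths and cycles. Each path is followed by the first element of an intact long segment; dissolve these segments too. Now every maximal path of dissolved elements ends with a whole long segment, so it has length at least $\tau$. The dictionary entries of the intact segments are still correct. Cut the $O(\tau)$ dissolved elements into new segments.
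\end{proof}

Number the carrier slots by $[m]$, where $m=O(\varphi n)$. On insertion, a carrier $y$ receives a \defn{name}: the number of a carrier slot of $\bin(y)$ that is not the name of another carrier. W.h.p.\ one is available. The name has nothing to do with the slot that $y$ occupies. Free names and free carrier slots are kept in lists within each bin, with $O(\log\ell)$-bit pointers.

We store the offset of each name within its bin in the retrieval structure of Demaine et al.~\cite{dmpp}. That structure maintains $v$-bit values for $m$ keys of $O(\log m)$ bits in $O(mv+m\log\log m)$ bits, and it takes constant time per operation w.h.p. Its answer on an absent key is arbitrary. Here it uses $O(\varphi n\log\ell)$ bits.

Each empty carrier slot holds a distinct unused name. Let $f$ map an occupied slot to the name of its carrier, and an empty slot to the name written in it. This is a permutation of $[m]$, and we apply Lemma \ref{lem:invert} with $\tau=1/\varphi$.
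\begin{itemize}
\item A query for $y$ retrieves a name $v$ and compares $y$ with the content of slot $f^{-1}(v)$.
\item A deletion overwrites the carrier with its name. This leaves $f$ unchanged.
\item An insertion of $y$ into slot $a$ with name $v$ finds the empty slot $a'=f^{-1}(v)$. It writes the old value $f(a)$ into $a'$, and then writes $y$ into $a$. This exchanges two values of $f$, and it moves no key.
\end{itemize}

\begin{thm}\label{thm:expected}
Fix $\eps>0$, and let $(1+\Omega(1))\log n\le w\le O(\log n)$. There is a hash table for up to $n$ keys that is initialized in $O(n)$ expected time and assumes no ideal hash functions. On any sequence of $\poly n$ operations it fails with probability $1/\poly n$, and it has the following guarantees.
\begin{itemize}
\item \textbf{Time.} Each operation takes constant expected time.
\item \textbf{Space.} The table occupies $n+O(n/\log^{2-\eps}n)$ words.
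\item \textbf{Stability.} No record ever moves.
\end{itemize}
\end{thm}
\begin{proof}
An operation handles at most one user key and one dummy. Each is a carrier with probability $\varphi$, and it then costs $O(1/\varphi)$ expected time by Lemma \ref{lem:invert}. Ordinary keys, sampling, and sealing cost constant expected time per step.

There are $n+2n/\ell^4$ slots. The buffers, names, and linked lists take $O(\varphi n\log\ell)$ bits. The rescue dictionaries take $O(n/\ell^3)$ words by Lemma \ref{lem:carriers}, and the shortcuts take $O(\varphi^2n)$ words. Everything else takes $n^{1-\Omega(1)}$ words. Since $\varphi^2=\ell^{-2+\eps}$, the space bound follows. No procedure relocates a key.
\end{proof}

\begin{rmk}
By Theorem \ref{thm:lower}, the exponent $2-\eps$ cannot be replaced by $2$. We do not know whether expected constant time is compatible with $n/\log^{2-o(1)}n$ extra words.
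\end{rmk}

\section{Other Related Work}\label{sec:related}

Constant-time operations at load factor $1-o(1)$ were first obtained by Arbitman, Naor, and Segev \cite{ans}. When keys may be moved and compressed, Bender et al.~\cite{bfkkl} come within $O(\log^{(k)}n)$ bits per key of the information-theoretic minimum with $O(k)$ update time, and Li et al.~\cite{llyz} prove that this trade-off is optimal. The use of the order of the keys as storage in constant-time static tables predates partner hashing; see Fiat and Naor \cite{fn}.

For long records, the closest earlier result is the tiny-pointer construction \cite{tiny}, which makes $v$-bit values stable at a cost of $O(\log v)$ bits each by adding a layer of indirection. Theorem \ref{thm:main} obtains this overhead for whole records, together with resizing and $1+o(1)$ cache misses.

Our lower bound needs deletions. Without them, Farach-Colton, Krapivin, and Kuszmaul \cite{fkk} reach load factor $1$ with no reordering and with constant amortized expected time for successful queries. Random replacement workloads like ours also underlie lower bounds for tiny pointers \cite{tiny} and for open addressing with fixed probe sequences \cite{kk}.

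Whether randomness can be avoided altogether, another question raised in \cite{iceberg}, was recently answered negatively \cite{yz}. For polynomial universes and linear space, the optimal deterministic time is now known to be $(\log\log n)^{1+o(1)}$ \cite{hkkl}.

\end{document}
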